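# Polylogarithmic Φ-regret in self-play for arbitrary deviation classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give uncoupled learning dynamics for $n$-player general-sum games in which each player's regret against any finite class $\Phi$ of deviations is $O(\sqrt n\,\log|\Phi|\,\log^{6.5}T)$, whatever the number of actions. For linear and low-degree swap regret over arbitrary convex sets, we obtain polylogarithmic regret with polynomial work per round. The best previous efficient bounds were $\tilde O(T^{1/3})$ for linear deviations on polytopes and of order $\sqrt T$ in general. We also prove that the dependence on $n$ and $|\Phi|$ is optimal for deterministic dynamics, up to factors polylogarithmic in $n$.

## 1. The problem and the results

### Model

Player $i\in[n]$ has a compact action set $A_i\subset\mathbb R^{d_i}$ with convex hull $X_i$. Her payoff $U_i:\prod_jX_j\to[-1,1]$ is affine in each argument. This covers normal-form games, extensive-form games in sequence form, and multilinear games on convex sets.

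In round $t$, she plays a finitely supported distribution $p_i^t$ on $A_i$ and observes the affine function
$$f_i^t=\mathbb E_{a_{-i}\sim p^t_{-i}}U_i(\cdot,a_{-i}).$$
A *deviation* is a map $\psi:A_i\to X_i$. Her regret against a class $\Phi_i$ of deviations is
$$\mathrm{Reg}_i(T)=\sup_{\psi\in\Phi_i}\sum_{t=1}^T\mathbb E_{a\sim p_i^t}\big[f_i^t(\psi(a))-f_i^t(a)\big].$$
Constant maps give external regret. Affine maps give linear swap regret, for which playing the mean of $p_i^t$ is equivalent to playing $p_i^t$. The average joint play is a $\Phi$-equilibrium with error at most $\max_i\mathrm{Reg}_i(T)/T$.

Dynamics are *uncoupled* if player $i$ uses only $A_i$, $\Phi_i$, $n$, the round number and her own feedback.

### Previous results

Below, $m$ is the number of actions in a normal-form game.

- **External regret.** Daskalakis, Fishelson and Golowich [2] proved the first polylogarithmic bound in general-sum games. Horizon-independent bounds followed [3, 4]. The best is $O(\sqrt n\log m)$, due to Soleymani and Piliouras [5]. Ha and Luo [6] match it and leave its optimality open. Tsuchiya [7] proves an $\Omega(\log m)$ lower bound for two players. We know of no algorithm-independent lower bound that grows polynomially with $n$.
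- **Swap regret.** Mai [8] obtains a horizon-independent bound $\mathrm{poly}(n,m)$. When strategies form a polytope, $m$ can be exponential in its dimension.
- **Linear swap regret.** Pollatos and Marchesi [9] obtain $O(\log T)$ in extensive-form games and $\tilde O(T^{1/3})$ on polytopes given by inequalities. On general convex sets, the best efficient bounds we know are the adversarial ones, of order $\sqrt T$ [10, 11].
- **Nonlinear deviations.** For low-degree polynomials and other classes of polynomial dimension, the best efficient bounds we know are again of order $\sqrt T$ [11, 12, 13].

The obstacle is that $\Phi$-regret algorithms play a fixed point of a learned deviation [14]. Fast-rate proofs need this fixed point to move slowly, and in general it is unstable [9].

### New results

**Theorem 1 (every finite class).** There are deterministic uncoupled dynamics such that, in every game, for all finite classes with $|\Phi_i|\ge2$, all $i$ and all $T\ge2$,
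$$\mathrm{Reg}_i(T)=O\big(\sqrt n\,\log|\Phi_i|\,\log^{6.5}T\big).$$

For the efficient version, drop the index $i$ and assume the following.

- The set $X\subset\mathbb R^d$ contains the unit ball and lies in the ball of radius $R$, both centered at $0$.
- We have a separation oracle for $X$ and a linear optimization oracle that returns points of $A$.
- We can evaluate maps $\psi_\theta:A\to\mathbb R^d$ that are linear in $\theta\in\mathbb R^D$ and satisfy $|\psi_\theta(a)|\le\kappa|\theta|$, where $\kappa\ge1$.

Let
$$\Theta=\{\theta:|\theta|\le\kappa,\ \psi_\theta(A)\subseteq X\},\qquad \Phi=\{\psi_\theta:\theta\in\Theta\}.$$
No oracle for $\Theta$ is assumed.

**Theorem 2 (efficient dynamics).** There are randomized uncoupled dynamics such that, with probability one, every player has, for all $T\ge2$,
$$\mathrm{Reg}(T)=O\big(\sqrt n\,dRD^3\,\log^{6.5}T\,\log(\kappa ndRDT)\big).$$
Each round takes an expected $\mathrm{poly}(d,D,\log(\kappa nRT))$ real arithmetic operations and oracle calls.

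Standard rounding gives $R=O(d^{3/2})$ [15]. All affine self-maps of $X$ are covered with $D=d(d+1)$ and $\kappa=\mathrm{poly}(d,R)$. So **linear swap regret is $\sqrt n\,\mathrm{poly}(d,\log(nT))$ on every convex body**.

The theorem also covers polynomial deviations of fixed degree on sets of $0/1$ vectors, including extensive-form strategies. There $D$ is polynomial in the length of the vectors, and so is $\log\kappa$ by Cramer's rule.

**Theorem 3 (lower bound).** Let $n$ be sufficiently large and $2\le m\le2^n$. Consider any deterministic algorithm that chooses all players' mixed strategies from all their past feedback. There are an $n$-player, $m$-action game and a time $T\le n^2$ at which some player has external regret
$$\Omega\big(\sqrt{n/\log n}\,\log m\big).$$

Thus the factor $\sqrt n\log|\Phi|$ in Theorem 1 is necessary up to $\mathrm{polylog}(n)$. The bound of [5, 6] is optimal among deterministic dynamics up to a factor $O(\sqrt{\log n})$.

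### The idea

We start from the key idea of Ding, Yang, Luo and Fang [1], which builds on [2]. When several distributions receive feedback that is a "polynomial-like" function of all of them, that feedback is smooth in time to order $\log T$. Each distribution can then pay for its errors with its own variance term. No cancellation between different distributions is needed.

Unstable fixed points destroy this smoothness. We therefore freeze the fixed point for a short block of rounds, and slowly switch on a multiplicative tilt toward the predicted payoff. Within the block, the feedback is nearly a polynomial in the strength of the tilt. The tilt earns a Dirichlet form, which replaces the variance and pays for the second-order cost of learning. Between blocks, the fixed point may jump arbitrarily.

We also borrow multiplicative corrections from [5], high-order prediction from [3, 4], and clairvoyant play from [16]. Complex-analytic estimates and polynomial inequalities are used for Optimistic Hedge in [17].

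### Conventions

It suffices to prove Theorems 1 and 2 for a known horizon $T$, with the bound holding at all earlier times. To remove this knowledge, restart on epochs of lengths $2^{2^j}$. Regret is subadditive and the epoch bounds grow geometrically, so this costs a constant factor.

Fix
$$k=16+\lceil\log_2T\rceil,\qquad \delta=4^{-k},\qquad B=16k^3,\qquad \varepsilon=\frac1{16\sqrt{nk}}.$$
Let $\mathcal F$ be the space of affine functions on $X$, with norm $\|f\|=\max_X|f|$.

## 2. Tilts

Let $\mu$ be a finitely supported distribution over maps $\psi:A\to\mathbb R^d$, and let $0<\gamma\le1$.

**Definition.** A *$\gamma$-tilt for $\mu$* is a finitely supported random pair $(a,L)$ with the following properties.

- We have $a\in A$, and $L$ is a linear functional on $\mathcal F$ with $\|L\|\le1$ and $\mathbb EL=0$.
- For an independent $\psi\sim\mu$, we have $\psi(a)\in X$ almost surely.
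- Writing $\Delta f=f(\psi(a))-f(a)$, every $f$ with $\|f\|\le1$ satisfies
$$\mathbb E[\Delta f]\le\delta,\qquad \mathbb E[L(f)\,\Delta f]+\gamma\,\mathbb E[(\Delta f)^2]\le\delta.\tag{1}$$

For $\|h\|\le1$, a tilt defines a probability distribution on $A$:
$$p[h](a_0)=\mathbb E\big[(1+L(h))\mathbf 1_{a=a_0}\big].$$

**Lemma 1.** Every finitely supported distribution $\mu$ over deviations has a $\frac14$-tilt.

*Proof.* Define a Markov chain on $A$. From $a$, draw $\psi\sim\mu$, then draw the next state from a finitely supported distribution on $A$ with mean $\psi(a)$.

Start the chain at any point. Let $a$ be its state at a uniformly random time in $\{1,\dots,\lceil2/\delta\rceil\}$, and let $a'$ be the next state. Telescoping gives
$$|\mathbb E[g(a')-g(a)]|\le\delta\quad\text{for every }g:A\to[-1,1].$$
Taking $g=f$ proves the first inequality in (1).

Set $L(f)=\frac12(f(a)-\mathbb Ef(a))$. Apply the identity $2x(y-x)=y^2-x^2-(y-x)^2$ to $x=f(a)$ and $y=f(a')$. Using $g=f^2$ and $g=f$ gives
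$$\mathbb E[L(f)\Delta f]\le-\tfrac14\mathbb E(f(a')-f(a))^2+\tfrac\delta4+\tfrac\delta2.$$
Finally, $\mathbb E(f(a')-f(a))^2\ge\mathbb E(\Delta f)^2$ by Jensen's inequality. ∎

## 3. One block of play

A block consists of rounds $t=0,\dots,B$. Before it starts, each player fixes a distribution $\mu$ and a tilt for it. Different players may use different values of $\gamma$.

Let $\omega_t=(t/B)^k$. Let $c_1,\dots,c_k$ be the Lagrange weights for extrapolating to $0$ from the nodes $1,4,\dots,k^2$:
$$c_j=\prod_{l\in[k]\setminus\{j\}}\frac{l^2}{l^2-j^2}=2(-1)^{j-1}\binom{2k}{k+j}\Big/\binom{2k}{k}.$$
They satisfy $\sum_j|c_j|\le4^k/\binom{2k}k\le2\sqrt k$.

**Block rule.** In round $0$, play $p[0]$. In round $t\ge1$, play
$$p[\varepsilon\omega_t\hat f^t],\qquad\text{where}\quad\hat f^t=\sum_{j=1}^kc_j\,f^{\max(t-j^2,\,0)}.$$
This is a valid strategy because $\|\varepsilon\hat f^t\|\le2\sqrt k\,\varepsilon<1$. We set $\hat f^0=0$.

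**Lemma 2.** Suppose all players follow the block rule. For each player there is an $\mathcal F$-valued polynomial $P$ of degree less than $k$ such that
$$\|f^t-P(\omega_t)\|\le2\delta\quad(0\le t\le B),\qquad \|\hat f^t-f^t\|\le3\delta\quad(1\le t\le B).$$

*Proof.* We work with tuples $h=(h_1,\dots,h_n)$ of complex-valued affine functions, normed by $\max_i\max_{X_i}|h_i|$.

*The feedback map.* Extend each $L_j$ complex-linearly. Multiplying $h_j$ by a phase and taking real parts shows that $|L_j(h_j)|\le\|h_j\|$ still holds. With the players' tilts independent, define the polynomial map
$$\Psi(h)_i=\mathbb E\Big[U_i(\cdot,a_{-i})\prod_{j\ne i}(1+L_j(h_j))\Big].$$
The feedback in round $t$ is $f^t=\Psi(\varepsilon\omega_t\hat f^t)$.

Put $r=n^{-1/2}$. If $\|h\|\le r$, then $\mathbb EL_j=0$ gives $\mathbb E|1+L_j(h_j)|^2\le1+r^2$. Hence
$$\|\Psi(h)\|\le(1+1/n)^{n/2}<2.$$
By Cauchy's estimate, $\Psi$ is $(4/r)$-Lipschitz on the ball $\|h\|\le r/2$. Note that $4\varepsilon/r=1/(4\sqrt k)$.

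*An ideal trajectory.* For complex $|\zeta|\le8$, the map $f\mapsto\Psi(\varepsilon\zeta f)$ sends the ball $\|f\|\le2$ into itself. It is a $\frac12$-contraction there, because $k\ge16$.

Its fixed point $\chi(\zeta)$ is the uniform limit of the iterates from $0$, which are polynomials in $\zeta$ with real coefficients. So $\chi$ is holomorphic and bounded by $2$ on $|\zeta|<8$. Its Taylor polynomial $P$ of degree $k-1$ is real and satisfies
$$\|\chi(\omega)-P(\omega)\|\le2\sum_{j\ge k}8^{-j}\le\delta\qquad(0\le\omega\le1).\tag{2}$$

For real $t\le B$, define $g(t)=\chi\big((\max(t,0)/B)^k\big)$. This function is constant for $t\le0$, and its first $k-1$ derivatives vanish at $0$.

If $t\in[0,B]$ and $|\tau-t|\le B/k$, then $|\tau/B|^k\le e<8$. By Cauchy's estimate, $g^{(k-1)}$ is therefore Lipschitz with constant $2\,k!\,(k/B)^k$. The remainder formula for Lagrange interpolation gives
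$$\Big\|g(t)-\sum_jc_j\,g(t-j^2)\Big\|\le2(k/B)^k\prod_{j=1}^kj^2\le2\cdot16^{-k}\le\delta.\tag{3}$$

*Actual play tracks it.* We prove by induction that $\|f^t-g(t)\|\le\delta/(2\sqrt k)$. Initially, $f^0=\Psi(0)=g(s)$ for all $s\le0$.

If the claim holds before time $t$, then (3) and $\sum_j|c_j|\le2\sqrt k$ give $\|\hat f^t-g(t)\|\le2\delta$. We have $g(t)=\Psi(\varepsilon\omega_tg(t))$, and both $\varepsilon\omega_tg(t)$ and $\varepsilon\omega_t\hat f^t$ have norm at most $r/2$. Therefore
$$\|f^t-g(t)\|\le\frac{2\delta}{4\sqrt k},$$
which completes the induction. These bounds and (2) prove the lemma. ∎

Let $\rho(\psi)$ be a player's regret against $\psi$ during the block:
$$\rho(\psi)=\sum_{t=0}^B\mathbb E\big[(1+\varepsilon\omega_tL(\hat f^t))\,\Delta f^t\ \big|\ \psi\big].$$

**Lemma 3 (block inequality).** Suppose all players follow the block rule. A player using a $\gamma$-tilt for $\mu$ has
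$$\mathbb E_{\psi\sim\mu}\big[\rho(\psi)+\eta\,\rho(\psi)^2\big]\le\frac1T,\qquad\text{where }\ \eta=\frac{\gamma\varepsilon}{128B^2}=\frac{\gamma}{2^{19}\sqrt n\,k^{6.5}}.\tag{4}$$

*Proof.* Define the seminorm $\|f\|_\Delta=(\mathbb E(\Delta f)^2)^{1/2}$, which is at most $2\|f\|$. Put
$$S=\Big(\sum_{t=0}^B\omega_t\|f^t\|_\Delta^2\Big)^{1/2}.$$

*First moment.* By Lemma 2, for $t\ge1$, replacing $\hat f^t$ by $f^t$ changes $\mathbb E[L(\hat f^t)\Delta f^t]$ by at most $6\delta$. So (1) gives
$$\mathbb E_\mu\rho\le-\gamma\varepsilon S^2+(B+1)(1+7\varepsilon)\delta\le-\gamma\varepsilon S^2+2B\delta.\tag{5}$$

*$S$ controls every round.* The early weights $\omega_t$ are tiny. Nevertheless, we claim that
$$\max_t\|f^t\|_\Delta\le2S+12\delta.\tag{6}$$

Let $M=\max_{\omega\in[0,1]}\|P(\omega)\|_\Delta$, attained at $\omega^*$. If $M=0$, then (6) follows from Lemma 2. Otherwise consider the scalar polynomial
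$$q(\omega)=\mathbb E[\Delta P(\omega)\,\Delta P(\omega^*)]/M.$$
On $[0,1]$ it satisfies $|q(\omega)|\le\|P(\omega)\|_\Delta\le M$, and $q(\omega^*)=M$. Markov's polynomial inequality gives $|q'|\le2k^2M$ on $[0,1]$. Hence $\|P\|_\Delta\ge M/2$ on a subinterval of length $1/(4k^2)$.

Let $I$ be the part of this subinterval in $[2^{-k},1]$. Its length is at least $3/(16k^2)$. The grid gaps satisfy
$$\omega_t-\omega_{t-1}\le k\omega_t/t\le k/B=1/(16k^2).$$
So the gaps with $\omega_t\in I$ sum to at least $1/(8k^2)$. For those indices $t\ge B/2$, so each gap is at most $\omega_t/(8k^2)$. It follows that $\sum_{t:\omega_t\in I}\omega_t\ge1$.

By Lemma 2, $\|f^t\|_\Delta$ and $\|P(\omega_t)\|_\Delta$ differ by at most $4\delta$. Thus $S\ge M/2-4\delta$ and $\max_t\|f^t\|_\Delta\le M+4\delta$. This proves (6).

*Second moment.* The inequalities of Minkowski and Jensen, followed by (6), give
$$(\mathbb E_\mu\rho^2)^{1/2}\le2\sum_{t=0}^B\|f^t\|_\Delta\le8B(S+6\delta).$$
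Hence $\eta\,\mathbb E_\mu\rho^2\le\gamma\varepsilon(S^2+36\delta^2)$. Adding (5) bounds the left side of (4) by $3B\delta=48k^34^{-k}\le1/T$. ∎

## 4. Proof of Theorem 1

Each player gives $\psi\in\Phi$ the weight $\exp(\eta\sum\rho(\psi))$, where the sum runs over completed blocks and $\eta$ is as in (4) with $\gamma=\frac14$. She normalizes these weights to obtain $\mu$. She then plays the next block with the tilt of Lemma 1, whose law is a deterministic function of $\mu$.

We have $|\rho|\le4B$, so $\eta|\rho|\le1$. Since $e^x\le1+x+x^2$ for $|x|\le1$, Lemma 3 gives
$$\mathbb E_\mu e^{\eta\rho}\le1+\eta/T.$$
There are at most $T$ blocks, so the total weight never exceeds $|\Phi|e^\eta$. An unfinished block adds at most $4B$ to the regret. At every time up to $T$, the regret is therefore at most
$$\eta^{-1}\log|\Phi|+1+4B=O\big(\sqrt n\log|\Phi|\log^{6.5}T\big).\qquad∎$$

## 5. Proof of Theorem 2

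We need efficient replacements for Lemma 1 and for exponential weights. Following the semi-separation idea of [10, 13], we use a candidate deviation until we find an action that it maps outside $X$.

### 5.1 Computing a tilt

**Lemma 4.** Let $\mu$ be an explicit distribution over evaluable maps $A\to\mathbb R^d$. In expected time $\mathrm{poly}(d,|\mathrm{supp}\,\mu|,\log(R/\delta))$, one can find either

- a *violation*, meaning $a\in A$ and $\psi\in\mathrm{supp}\,\mu$ with $\psi(a)\notin X$; or
- a $\frac1{8dR}$-tilt for $\mu$.

*Proof.* Put $\lambda=1/(4dR)$.

*Step 1: random linear objectives have stable maximizers.* Fix $b\in\mathbb R^d$ and $Q\succ0$, and write $|x|_Q^2=x^\top Qx$. Draw $v$ uniformly from the unit ball. We claim that, with probability at least $\frac12$, some $a\in X$ satisfies
$$\langle b+Qv,\,x-a\rangle+\lambda|x-a|_Q^2\le0\qquad\text{for all }x\in X.\tag{7}$$
Such an $a$ is the unique maximizer of $\langle b+Qv,\cdot\rangle$, so the optimization oracle returns it.

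We use a contact-set argument of Alexandrov–Bakelman–Pucci type. Consider the compact set of pairs $(z,a)$ such that $|z|\le1-\frac1{2d}$ and $a$ maximizes $\langle b+Qz,x\rangle+\lambda|x|_Q^2$ over $X$. For each pair, set $v=z+2\lambda a$. Then $|v|\le1$, and expanding the optimality inequality gives (7).

For two such pairs, adding their optimality inequalities gives $(z-z')^\top Q(a-a')\ge0$. Consequently $|v-v'|_Q\ge|z-z'|_Q$. So $v\mapsto z$ is a well-defined map, 1-Lipschitz in $|\cdot|_Q$, from a compact set of good vectors $v$ onto the ball of radius $1-\frac1{2d}$. Such a map cannot increase volume. The claim follows because $(1-\frac1{2d})^d\ge\frac12$.

*Step 2: a response oracle.* Whenever the optimization oracle returns an action $a$, we test every $\psi(a)$ for membership in $X$ and stop if we find a violation. Otherwise define $G(a)=\mathbb E_\mu[\psi(a)-a]$ and
$$Z(a,v)=\Big(G(a),\ \ \tfrac12\big(vG(a)^\top+G(a)v^\top\big)+\lambda\,\mathbb E_\mu(\psi(a)-a)(\psi(a)-a)^\top\Big).$$
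Its Euclidean norm is at most $5R$.

When (7) holds, averaging it over $x=\psi(a)$ gives $\langle(b,Q),Z(a,v)\rangle\le0$. We can test this last inequality directly. So at most two trials, in expectation, produce a violation or a pair $(a,v)$ that satisfies it.

*Step 3: ellipsoid against hope* (as in [18]). Run the central-cut ellipsoid method on
$$Y=\{(b,Q):|b|\le1,\ 0\preceq Q\preceq I\}.$$
If the center $y$ is not interior to $Y$, use a cut that retains $Y$. Otherwise find $Z_j=Z(a_j,v_j)$ with $\langle y,Z_j\rangle\le0$ and retain $\{y':\langle y'-y,Z_j\rangle\ge0\}$. Stop at once if $Z_j=0$.

Suppose some $y\in Y$ has $\langle y,Z_j\rangle\ge\delta/2$ for every $j$ found so far. Then all these inner products are positive on $y+\frac{\delta}{40dR}(Y-y)$, so this set has been retained. It contains a ball of radius $\delta/(80dR)$. After $\mathrm{poly}(d,\log(R/\delta))$ cuts, the ellipsoid is too small for this. At that point
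$$\max_{y\in Y}\min_j\langle y,Z_j\rangle\le\delta/2.$$

By the minimax theorem, some convex combination $\bar Z$ of the $Z_j$ has $\max_Y\langle y,\bar Z\rangle\le\delta/2$. Convex programming finds one with value at most $\delta$ within the stated time. Its weights define a random pair $(a,v)$. Writing $\bar Z=(\bar G,H)$, we have $|\bar G|\le\delta$ and $H\preceq\delta I$.

*Step 4: the tilt.* If $f$ has gradient $u$, then $|u|\le\|f\|$, because $X$ contains the unit ball. Set $L(f)=\frac12\langle v-\mathbb Ev,u\rangle$. Then $\|L\|\le1$ and $\mathbb EL=0$. For $\|f\|\le1$ we have $\mathbb E\Delta f=\langle u,\bar G\rangle\le\delta$, and
$$\mathbb E[L(f)\Delta f]+\tfrac\lambda2\mathbb E(\Delta f)^2=\tfrac12u^\top Hu-\tfrac12\langle\mathbb Ev,u\rangle\langle u,\bar G\rangle\le\delta.\qquad∎$$

### 5.2 A projective ellipsoid learner

Let $N=D+1$, and define the cone
$$\mathcal C=\{(w,w\theta):w\ge0,\ \theta\in\Theta\}\subset\mathbb R^N.$$
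Write an ellipsoid as $\mathcal E=\{y_0+\sum_{j=1}^Nz_je_j:|z|\le1\}$.

**Lemma 5.** Let $\varphi$ be a linear functional and let $\sigma=(\sum_j\varphi(e_j)^2)^{1/2}$. Suppose $1+\varphi(y_0)>\sigma$. Then the image $\mathcal E'$ of $\mathcal E$ under $y\mapsto y/(1+\varphi(y))$ is an ellipsoid, and
$$\frac{\mathrm{vol}\,\mathcal E'}{\mathrm{vol}\,\mathcal E}=\big((1+\varphi(y_0))^2-\sigma^2\big)^{-(N+1)/2}.$$
If $\ell$ is linear and $\mathcal E\supseteq\mathcal C\cap\{\ell\le1\}$, then $\mathcal E'\supseteq\mathcal C\cap\{\ell+\varphi\le1\}$.

*Proof.* The map is projective and has no pole on $\mathcal E$. So $\mathcal E'$ is an ellipsoid, computable by linear algebra.

The Jacobian is $(1+\varphi)^{-N-1}$. The volume ratio is therefore the average of $(\alpha+\sigma z_1)^{-N-1}$ over the unit ball, where $\alpha=1+\varphi(y_0)$. By homogeneity we may assume $\alpha^2-\sigma^2=1$. The integrand is then the Jacobian of
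$$z\mapsto\frac{(\sigma+\alpha z_1,\,z_2,\dots,z_N)}{\alpha+\sigma z_1}.$$
This map is a bijection of the unit ball, so the average is $1$.

For the containment, note that $\ell>0$ on $\mathcal C\setminus\{0\}$, since otherwise $\mathcal E$ would contain a ray. Let $y\in\mathcal C\setminus\{0\}$ satisfy $\ell(y)+\varphi(y)\le1$. Then $1-\varphi(y)\ge\ell(y)>0$. The point $y/(1-\varphi(y))$ lies in $\mathcal C\cap\{\ell\le1\}$ and maps to $y$. The origin maps to itself. ∎

**State.** Let $\eta$ be as in (4) with $\gamma=1/(8dR)$. The learner keeps a budget $\beta$ and the linear functional $\ell$ on $\mathbb R^N$ given by
$$\ell(w,w\theta)=w\Big(\beta-\sum_{\text{completed blocks}}\rho(\psi_\theta)\Big).$$
Here feedback functions are extended affinely to $\mathbb R^d$, so $\rho(\psi_\theta)$ is affine in $\theta$. She also keeps an ellipsoid satisfying
$$\mathcal E\supseteq\mathcal C\cap\{\ell\le1\}.\tag{8}$$
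Initially $\beta=1$ and $\mathcal E$ is the ball of radius $2\kappa$. As in Lemma 5, (8) forces $\ell>0$ on $\mathcal C\setminus\{0\}$. Hence **the regret over completed blocks is at most $\beta$**.

**Algorithm.** Call the $2N$ points $y_0\pm e_j/(2N)$ *test points*. Let $w_0$ be the first coordinate of $y_0$. Repeatedly perform the first applicable step.

1. If a test point has $w\le0$, cut $\mathcal E$ with the halfspace $w\ge0$.
2. If $w_0>\eta/(4N^3)$, increase $\beta$ by $s=1/(4N^3w_0)$ and apply Lemma 5 with $\varphi=sw$.
3. Write each test point as $(w,w\theta)$, and let $\mu$ give $\psi_\theta$ probability $w/(2Nw_0)$. Run Lemma 4.
   - (a) If it returns a violation, the separation oracle gives $u,\tau$ with $\max_{x\in X}\langle u,x\rangle\le\tau<\langle u,\psi_\theta(a)\rangle$. Cut $\mathcal E$ with $\{(w,\theta'):\langle u,\psi_{\theta'}(a)\rangle\le\tau w\}$.
   - (b) If it returns a tilt, play one block with it. Then apply Lemma 5 with $\varphi(w,w\theta)=-w\rho(\psi_\theta)$.

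In steps 2 and 3, every test point has $0<w<2w_0$.

**Cuts.** Each cutting halfspace contains $\mathcal C$, and its interior misses a test point. In coordinates where $\mathcal E$ is the unit ball, the retained part thus lies in $\{z_1\le1/(2N)\}$ after a rotation.

The standard shallow-cut update [15, §3.3] encloses this part of the ball in an ellipsoid of relative volume at most $e^{-1/(20N)}$. A cut therefore preserves (8) and lowers $\log\mathrm{vol}\,\mathcal E$ by at least $1/(10N^2)$.

**Step 2.** Here $\varphi(y_0)=1/(4N^3)$ and $\sigma^2\le N(2Nw_0s)^2=1/(4N^3)$. So
$$(1+\varphi(y_0))^2-\sigma^2\ge1+1/(4N^3).$$
By Lemma 5, the step preserves (8) and lowers the log-volume by at least $1/(10N^2)$. It raises $\beta$ by at most $1/\eta$.

**Step 3(b).** The center is the average of the test points, so $\varphi(y_0)=-w_0\mathbb E_\mu\rho$. Each $e_j$ is $N$ times the difference of two test points, so
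$$\sigma^2\le2N^2\sum_{\text{test points}}w^2\rho^2\le8N^3w_0^2\,\mathbb E_\mu\rho^2\le2\eta w_0\,\mathbb E_\mu\rho^2.$$
Lemma 3 now gives $2\varphi(y_0)-\sigma^2\ge-2w_0/T$. In particular, $1+\varphi(y_0)>0$ and
$$(1+\varphi(y_0))^2-\sigma^2\ge1-2w_0/T>0.$$
Thus Lemma 5 applies and preserves (8). The log-volume rises by at most $2(N+1)w_0/T\le1/T$.

**Counting steps.** Let $J$ be the number of steps of types 1, 2 and 3(a) so far. Then $\beta\le1+J/\eta$.

On $\mathcal C$ we have $\ell\le(\beta+2T)w$. Also, $\Theta$ contains the ball of radius $1/\kappa$ about $0$. By (8), $\mathcal E$ therefore contains a ball of radius $1/(4\kappa(\beta+2T))$. Comparing with the initial volume gives
$$\frac{J}{10N^2}\le1+N\log\big(8\kappa^2(1+J/\eta+2T)\big).$$
Hence $J=O(N^3\log(\kappa NT/\eta))$ throughout the run.

The regret is at most $1+J/\eta+4B$, and $1/\eta=O(\sqrt n\,dR\log^{6.5}T)$. This is the claimed regret bound. The bound on $J$ and Lemma 4 give the running time. ∎

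## 6. Proof of Theorem 3

We hide a chain of random constraints, in the spirit of Nemirovski [19]. The payoffs point toward the first violated constraint. Exact feedback could leak later constraints through tiny probabilities, so we add small corrections that cancel this leakage.

**The ideal game.** Put
$$\Lambda=\log n,\qquad \alpha=\sqrt{\Lambda/n},\qquad T=\lfloor cn\log m/\Lambda\rfloor,$$
where $c>0$ is a small absolute constant. For large $n$ we have $\log m\le T\le n^2$.

Draw independent uniform signs $\xi_l(i,j)$ for $l\in[T]$, $i\in[n]$ and $j\in[m]$. For a pure profile $s$, let $z_l(s)=\alpha\sum_i\xi_l(i,s_i)$. Let $z_l^i(s_{-i})$ be the same sum with player $i$ omitted. Define
$$g(x)=\frac1{1+n^{-7}e^x},\qquad q_l(z)=g(z_l)\prod_{j<l}(1-g(z_j)),\qquad V_i(s)=\sum_lq_l(z^i)\,\xi_l(i,s_i).$$

The weights $q_l$ are nonnegative and satisfy
$$q_{t+1}(z)\le1-\sum_{l\le t}q_l(z)=\prod_{l\le t}(1-g(z_l))\le n^{-7}e^{z_t}.\tag{9}$$
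In particular they sum to at most $1$, so $|V_i|\le1$. We also have
$$\|q(z)-q(z')\|_1\le2\|z-z'\|_\infty,\qquad \sum_lq_l(z)z_l\le21\Lambda.\tag{10}$$
The first bound holds because differentiation gives $\sum_l|\partial q_l/\partial z_j|\le2q_j$. For the second, the indices with $z_l\le14\Lambda$ contribute at most $14\Lambda$ in total. Each other index contributes at most $z_ln^7e^{-z_l}\le14\Lambda n^{-7}$.

**A good comparator.** Let $s_i^*$ be the smallest $j$ maximizing $\sum_l\xi_l(i,j)$. We use a standard fact: for $m\ge2$ and $T\ge\log m$, the expected maximum of $m$ independent sums of $T$ uniform signs is at least $c_0\sqrt{T\log m}$, where $c_0>0$ is absolute.

By symmetry in $l$, we get $\mathbb E\,\xi_l(i,s_i^*)\ge c_0\sqrt{\log m/T}$. So $\mathbb Ez_l(s^*)\ge c_0\Lambda/\sqrt c\ge60\Lambda$ for small $c$. The summands of $z_l(s^*)$ are independent across players. Hoeffding's inequality and a union bound show that, with probability $1-o(1)$,
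$$z_l(s^*)\ge56\Lambda\quad\text{for all }l.\tag{11}$$

On this event, (10) gives, for every profile $s$ and $z=z(s)$,
$$\begin{aligned}\sum_i\big[V_i(s_i^*,s_{-i})-V_i(s)\big]&\ge\frac1\alpha\sum_lq_l(z)\big(z_l(s^*)-z_l\big)-4n\alpha\\&\ge n\alpha\Big(56\sum_lq_l(z)-25\Big).\end{aligned}\tag{12}$$
Here we used $\|z-z^i\|_\infty\le\alpha$ and $\Lambda/\alpha=n\alpha$.

**Exactly consistent feedback.** We build games $U^1,\dots,U^T$, where $U^t$ depends only on $\xi_1,\dots,\xi_t$. In round $t$ we answer with the feedback of $U^t/2$. Extend the algorithm arbitrarily to histories that come from no valid game. Its product distribution $p^t$ then depends only on $\xi_1,\dots,\xi_{t-1}$.

Start with $U_i^1(s)=q_1(z^i)\xi_1(i,s_i)$. After round $t<T$, fix $i$ and let
$$W=\mathrm{span}(p_{-i}^1,\dots,p_{-i}^t)\subseteq\ell_1([m]^{n-1}).$$
By Auerbach's lemma, $W$ has a basis of $\ell_1$-unit vectors $b_j$ in which every coefficient of $w\in W$ has absolute value at most $\|w\|_1$. Choose this basis as a function of $W$, and set $\nu=\sum_j|b_j|$. Then $\nu$ has mass at most $T$ and is independent of $\xi_t$. Moreover, $|w|\le\|w\|_1\nu$ pointwise for all $w\in W$.

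By (9), the functional $w\mapsto\langle w,q_{t+1}(z^i)\rangle$ on $W$ has norm at most
$$\tau_{t,i}=n^{-7}\langle\nu,e^{z_t^i}\rangle.$$
By the Hahn–Banach theorem, it is represented on $W$ by a function $h_{t,i}(s_{-i})$ with $\|h_{t,i}\|_\infty\le\tau_{t,i}$. Set
$$U_i^{t+1}(s)=U_i^t(s)+\big(q_{t+1}(z^i)-h_{t,i}(s_{-i})\big)\,\xi_{t+1}(i,s_i).$$
The added term contributes exactly zero to the feedback at $p^1,\dots,p^t$. Hence the single game $U^T/2$ reproduces all the answers.

**Conclusion.** For fixed $s$, both $\mathbb Ee^{z_t(s)}$ and $\mathbb Ee^{z_t^i(s_{-i})}$ are at most $e^{n\alpha^2/2}=\sqrt n$. Therefore
$$\mathbb E\sum_{t,i}\tau_{t,i}\le nT^2n^{-6.5}\le n^{-1.5}.$$
By Markov's inequality, with probability $1-o(1)$ we have $\|U_i^T-V_i\|_\infty\le1/n$ for all $i$.

Since $p^t$ is independent of $\xi_t$, (9) likewise shows that $\mathbb E_{s\sim p^t}[1-\sum_lq_l(z(s))]$ has expectation at most $n^{-6.5}$. With probability $1-o(1)$, it is at most $\frac12$ for all $t$.

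Fix signs for which these two events and (11) hold. Then $U^T/2$ has payoffs in $[-1,1]$. By (12), the players' regrets against $s^*$ in this game sum to at least
$$\tfrac12T(3n\alpha-2)\ge Tn\alpha.$$
So some player has regret at least $T\alpha=\Omega(\sqrt{n/\log n}\,\log m)$. ∎

## 7. Remarks

**Adversarial opponents.** Theorems 1 and 2 use self-play only through (4), which a player can check from her own feedback. If it ever fails, she can switch permanently to any adversarial no-$\Phi$-regret algorithm. Against arbitrary opponents, her regret is then at most the stated bound plus that algorithm's regret.

**What remains open.** We have not optimized the powers of $\log T$ and $D$. Sharper bounds in $T$ are known for external regret, normal-form swap regret and linear swap regret in extensive-form games [5, 6, 8, 9]. We do not know whether a horizon-independent bound $\mathrm{poly}(n)\log|\Phi|$ holds for every class. Theorem 2 counts real arithmetic operations, and we have not analyzed its bit complexity. Theorem 3 leaves a factor $\sqrt{\log n}$ and does not cover randomized algorithms.

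## References

1. S. Ding, L. Yang, L. Luo, C. Fang. Optimizing over multiple distributions under generalized quasar-convexity condition. arXiv, 2024.
2. C. Daskalakis, M. Fishelson, N. Golowich. Near-optimal no-regret learning in general games. NeurIPS 2021.
3. M. Liu, G. Farina, A. Ozdaglar. Constant individual regret in general games. arXiv:2608.31166.
4. O. Abbadi, R. Laraki, P. Mertikopoulos. Constant regret in general games via higher-order optimism. arXiv:2609.04113.
5. A. Soleymani, G. Piliouras. Multiplicative optimism for constant regret in games. arXiv:2609.21976.
6. J. Ha, H. Luo. Cautiously adaptive Optimistic Hedge in general-sum games. arXiv:2611.41020.
7. T. Tsuchiya. Minimax optimal regret in matrix games. arXiv:2611.31149.
8. Mai. Preprint on horizon-independent swap regret, 2026, as reported in [9, 17].
9. V. Pollatos, A. Marchesi. Breaking the square-root barrier for linear swap regret in polyhedral games. arXiv:2611.33081.
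10. C. Daskalakis, G. Farina, M. Fishelson, C. Pipis, J. Schneider. Efficient learning and computation of linear correlated equilibrium in general convex games. arXiv:2412.20291.
11. I. Anagnostides, G. Farina, M. Fishelson, H. Luo, J. Schneider. Swap regret minimization through response-based approachability. arXiv:2602.06264.
12. B. H. Zhang, I. Anagnostides, G. Farina, T. Sandholm. Efficient Φ-regret minimization with low-degree swap deviations in extensive-form games. arXiv:2402.09670.
13. B. H. Zhang et al. Learning and computation of Φ-equilibria at the frontier of tractability. arXiv:2502.18582.
14. G. Gordon, A. Greenwald, C. Marks. No-regret learning in convex games. ICML 2008.
15. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
16. G. Piliouras, R. Sim, S. Skoulakis. Beyond time-average convergence: near-optimal uncoupled online learning via clairvoyant multiplicative weights update. NeurIPS 2022.
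17. Y. Dagan, N. Eisen, L. Erez, T. Koren. Optimistic Hedge in general-sum games: fundamental limits and regret bounds via temporal approximation. arXiv:2611.07078.
18. C. Papadimitriou, T. Roughgarden. Computing correlated equilibria in multi-player games. *J. ACM*, 2008.
19. A. Nemirovski. On parallel complexity of nonsmooth convex optimization. *J. Complexity*, 1994.
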